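\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{theomain}{Theorem}
\renewcommand{\thetheomain}{\Alph{theomain}}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\pr}{\operatorname{\mathbb{P}}}
\newcommand{\esp}{\operatorname{\mathbb{E}}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cku}[1]{\mathcal{C}^{#1}_1}

\title{Private empirical measures:\\ every scale takes its toll}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the best accuracy, in the Wasserstein metric, with which an empirical measure of $n$ points on an interval can be released under $\eps$-differential privacy is of order $(\log\eps n)^{3/2}/(\eps n)$. The same rate holds in dimension $d$ in duality with observables having $d$ derivatives. The main point is that, once observables are decomposed along a tree, the privacy costs of the different scales must add up, whatever the mechanism.

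The method also shows that the optimal mean squared error for the running counts of a stream of length $n$ is of order $(\log n)^3/\eps^2$, and more generally $(\log n)^{2d+1}/\eps^2$ for orthants of a $d$-dimensional grid. All results come with the sharp dependence on $\delta$ under $(\eps,\delta)$-privacy.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{Empirical measures and privacy}

Consider a data set $x=(x_1,\dots,x_n)$ of points of $[0,1]^d$, with empirical measure
\[\hat\mu_x=\frac1n\sum_{j=1}^n\delta_{x_j}.\]
One would like to publish a measure close to $\hat\mu_x$ while revealing little about any single point. Two data sets are \emph{neighbors} if they differ in one entry, and a randomized map $M$, called a \emph{mechanism}, is \emph{$(\eps,\delta)$-private} if for all neighbors $x,x'$ and all measurable $A$,
\[\pr[M(x)\in A]\le e^\eps\pr[M(x')\in A]+\delta.\]
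The case $\delta=0$ is \emph{pure} differential privacy \cite{DMNS}; in that case we set $\log(\eps/\delta)=+\infty$.

Accuracy will be measured by duality. For an integer $s\ge1$, let $\Cku{s}$ be the set of functions on $[0,1]^d$ whose partial derivatives of order at most $s-1$ are bounded by $1$, those of order $s-1$ being $1$-Lipschitz. We put
\[\lVert\nu\rVert_{\Cku{s}}=\sup_{f\in\Cku{s}}\lvert\nu(f)\rvert.\]
On the interval, $\lVert\nu_0-\nu_1\rVert_{\Cku{1}}$ is the Wasserstein distance $\mathrm W_1$ between the probability measures $\nu_0$ and $\nu_1$.

Our starting point is the \emph{decomposition method} of Kloeckner \cite{Klo}. One expands $f$ in a multiscale basis, and so bounds the supremum by a sum over basis elements in which $f$ no longer appears. At scale $2^{-j}$ there are about $2^{dj}$ elements, each weighted by $2^{-sj}$. For sampling errors, which are the subject of \cite{Klo}, number and weight balance when $s=d/2$. Privacy instead perturbs each coefficient by about $1/(\eps n)$, however little mass it sees, and the balance moves to $s=d$. At this critical regularity all scales contribute equally, and the problem is to find the power of the logarithm that results.

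\subsection{Private measures at the critical regularity}

Let
\[R_d(n,\eps,\delta)=\inf_M\sup_x\esp\big[\lVert M(x)-\hat\mu_x\rVert_{\Cku{d}}\big],\]
the infimum being over all $(\eps,\delta)$-private mechanisms with values in the probability measures on $[0,1]^d$.

\begin{theomain}\label{th:A}
For each $d\ge1$ there are $n_0,\delta_0>0$ such that, whenever $0<\eps\le1$, $0\le\delta\le\delta_0\eps$ and $\bar n:=\eps n\ge n_0$,
\[R_d(n,\eps,\delta)\asymp\frac{\log\bar n}{\bar n}\sqrt{\min\Big(\log\bar n,\ \log\frac\eps\delta\Big)},\]
with constants depending only on $d$. In particular, under pure privacy the optimal accuracy in $\mathrm W_1$ on the interval is of order $(\log\bar n)^{3/2}/\bar n$.
\end{theomain}

The question comes from Boedihardjo, Strohmer and Vershynin \cite{BSV}. On the interval they obtained the upper bound $(\log\bar n)^{3/2}/\bar n$ under pure privacy, and a lower bound of order $1/\bar n$. He, Vershynin and Zhu \cite{HVZ} then showed that the rate in $\mathrm W_1$ is exactly $\bar n^{-1/d}$ for $d\ge2$, leaving only the interval undecided. Instance-wise results, sharp up to logarithms, are in \cite{FMST}. For $d=1$ and $\delta>0$, Musco, Musco, Rosenblatt and Singh \cite{MMRS} reached $\log\bar n\sqrt{\log(1/\delta)}/\bar n$.

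The new part of Theorem \ref{th:A} is thus mainly the lower bound. Three features deserve mention:
\begin{itemize}
\item it applies to arbitrary mechanisms, whose noise may depend on the data and be correlated across scales in any way;
\item it shows that the mechanism of \cite{BSV} is optimal, and that pure privacy costs a factor $\sqrt{\log\bar n}$ more than privacy with fixed $\eps$ and $\delta>0$;
\item it identifies the whole transition between these two regimes.
\end{itemize}

\subsection{Running counts and orthants}

The same logarithms govern an older problem. Write $[n]=\{1,\dots,n\}$. The data set is now an array of bits $x\in\{0,1\}^{[n]^d}$, and one wants to publish all the sums
\[Sx(t)=\sum_{i\le t}x_i\qquad(t\in[n]^d),\]
where $i\le t$ is meant coordinatewise. Let
\[Q_d(n,\eps,\delta)=\inf_M\sup_x\esp\Big[\frac1{n^d}\sum_{t\in[n]^d}\big(M(x)_t-Sx(t)\big)^2\Big],\]
again over all $(\eps,\delta)$-private mechanisms.

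\begin{theomain}\label{th:B}
For each $d\ge1$ there are $n_0,\delta_0>0$ such that, whenever $n\ge n_0$, $n^{-1/2}\le\eps\le1$ and $0\le\delta\le\delta_0\eps$,
\[Q_d(n,\eps,\delta)\asymp\frac{(\log n)^{2d}}{\eps^2}\min\Big(\log n,\ \log\frac\eps\delta\Big),\]
with constants depending only on $d$. When $d=1$, the optimal mean \emph{absolute} error is of the order of the square root of this quantity.
\end{theomain}

For $d=1$ this is the problem of \emph{continual counting}. The binary tree mechanism of Dwork, Naor, Pitassi and Rothblum \cite{DNPR} and of Chan, Shi and Song \cite{CSS} is purely private, with mean squared error $O((\log n)^3/\eps^2)$. Later work improved the constant (see \cite{APST}), whereas the lower bound of Henzinger, Upadhyay and Upadhyay \cite{HUU} has order $(\log n)^2$. Theorem \ref{th:B} shows that the tree mechanism has the optimal order, even among mechanisms that see the whole stream in advance.

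For $d\ge2$ and pure privacy, trees and wavelets give $(\log n)^{3d}$ \cite{CSS,XWG}, and factorization norms give lower bounds of order $(\log n)^{2d}$ \cite{MNT,ENU}. The true exponent $2d+1$ lies strictly between the two.

To the best of our knowledge, the lower bounds of Theorems \ref{th:A} and \ref{th:B} were open in every dimension. We do not treat the \emph{maximal} error over $t$. For that problem, lower bounds matching the tree mechanism have been announced by Bairaktari and Larsen \cite{BL}. A bound on the maximum may be witnessed by a single exceptional time, so it does not imply a bound on the mean.

\subsection{The decomposition method, run backwards}

With $T$ scales, a data point enters $T$ coefficients. The usual purely private mechanisms give each scale a budget $\eps/T$, hence a noise of size $T/\eps$ on each coefficient of the counts. The scales then add in quadrature, and this produces $T^{3/2}$. We prove that no purely private mechanism can do better: \emph{most} coefficients must be wrong by about $T/\eps$.

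To see why, descend the tree at random, leaning at each node toward the child where one more data point would go furthest in the direction of the observed discrepancy. Each accurate coefficient on the way adds to a log-likelihood ratio, which privacy keeps bounded. This alone only controls the nodes that the biased path visits, and these form a vanishing part of the tree. The mechanism might be noisy there and accurate everywhere else. We therefore give the path a second bias, toward the subtrees containing more accurate coefficients. The proportion of such coefficients in a subtree is an average over many nodes, which one data point hardly affects, so the second bias is almost free.

Testing privacy at an index chosen from the output is in the spirit of fingerprinting arguments \cite{BUV,SU}, and the law of our path is a Riesz product, as in discrepancy theory \cite{Hal}. We also borrow the stopped test function of Ajtai, Koml\'os and Tusn\'ady \cite{AKT} and the orthogonal functions of Roth \cite{Roth}.

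\paragraph{Structure of the paper}
Section \ref{sec:upper} proves the upper bounds and is independent of the rest. Section \ref{sec:tree} contains the main estimate, stated for an abstract tree. The lower bounds of Theorems \ref{th:A} and \ref{th:B} are deduced from it in Sections \ref{sec:A} and \ref{sec:B}.

The symbols $\lesssim$, $\gtrsim$, $\asymp$ and the letters $c,C$ involve positive constants that depend at most on $d$ (in Section \ref{sec:tree}, on the degree of the tree).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Upper bounds by decomposition}\label{sec:upper}

\subsection{A noise adapted to finitely many directions}

Over a finite universe, pure privacy is known to cost at most logarithmic factors more than approximate privacy \cite{NTZ}. We need the following precise form of this principle.

\begin{lemm}\label{lem:noise}
Let $U$ be a finite set of at least two vectors of norm at most $1$ in a Euclidean space, and let $0<\eps\le1$, $0\le\delta\le\eps/2$. There is a random vector $W$ such that, for all $u\in U$, all measurable $A$ and all vectors $v$,
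\begin{align*}
\pr[W\pm u\in A]&\le e^\eps\pr[W\in A]+\delta,\\
\esp\big[\langle W,v\rangle^2\big]&\lesssim\eps^{-2}\min\Big(\log\lvert U\rvert,\log\frac\eps\delta\Big)\lVert v\rVert^2.
\end{align*}
\end{lemm}

\begin{proof}
Let $\Gamma$ be a standard Gaussian vector and $\Gamma_1$ a standard Gaussian variable, with density $\gamma$. We give one construction for each term of the minimum.

For $\delta>0$, take the classical $W=s\Gamma$ with $s=\eps^{-1}\sqrt{8\log(\eps/\delta)}\ge1/\eps$. Under the law of $W\pm u$, the log-likelihood ratio $L$ of $W\pm u$ to $W$ is Gaussian, with mean at most $1/(2s^2)\le\eps/2$ and variance at most $1/s^2$. Hence
\[\pr[W\pm u\in A]-e^\eps\pr[W\in A]\le\esp(1-e^{\eps-L})_+\le\frac1s\esp\Big(\Gamma_1-\frac{\eps s}2\Big)_+\le\eps\,e^{-\eps^2s^2/8}=\delta.\]

For the other term, put $\rho=1/\lvert U\rvert$. Let $(\zeta_u)_{u\in U}$ be independent variables, independent of $\Gamma$. Each equals $0$ with probability $1-\rho$, and otherwise has density $\frac12e^{-\lvert t\rvert}$. The density of $\Gamma_1+\zeta_u$ is $q=(1-\rho)\gamma+\rho h$, where $h=\gamma*\frac12e^{-\lvert\cdot\rvert}$ satisfies $\lvert h'\rvert\le h$ and $h(t)\ge ce^{-\lvert t\rvert}$. For a suitable $\lambda=C\sqrt{\log\lvert U\rvert}\ge2$, we have $\lvert t\rvert\gamma(t)\le\rho h(t)$ as soon as $\lvert t\rvert\ge\lambda$. Therefore
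\[\lvert q'(t)\rvert\le(1-\rho)\lvert t\rvert\gamma(t)+\rho h(t)\le\lambda q(t)\qquad\text{for all }t.\]
For $u\ne0$ let $\bar u=u/\lVert u\rVert$, and set
\[W=\frac\lambda\eps\Big(\Gamma+\sum_{u\in U\setminus\{0\}}\zeta_u\bar u\Big).\]
The density of $\Gamma+\zeta_u\bar u$ is the product of $q$ in the direction $\bar u$ with a Gaussian in the orthogonal directions. Translating by $t\bar u$ thus changes it by a factor at most $e^{\lambda\lvert t\rvert}$. Adding the remaining independent terms preserves this property, which gives the first inequality with $\delta=0$. Finally $\esp\zeta_u^2=2\rho$, so that $\esp\langle W,v\rangle^2\le3\lambda^2\eps^{-2}\lVert v\rVert^2$.
\end{proof}

\subsection{Fourier decomposition}

We prove the upper bound of Theorem \ref{th:A}. The argument follows the Fourier version of the method of \cite{Klo}; for $d=1$ and $\delta>0$ it is essentially that of \cite{MMRS}.

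Put $m=\lceil\bar n\rceil$ and $\ell=\min(\log\bar n,\log(\eps/\delta))$. Round the data to the grid of mesh $1/m$. The resulting empirical measure $\tilde\mu$ satisfies $\lVert\tilde\mu-\hat\mu_x\rVert_{\Cku d}\lesssim1/m$. For $\xi\in\mathbb Z^d$ let $e_\xi(y)=e^{i\pi\xi\cdot y}$, and define
\[\Phi(y)=\big(\lvert\xi\rvert^{-d/2}e_\xi(y)\big)_{0<\lvert\xi\rvert\le m^2},\qquad\text{so that}\quad\lVert\Phi(y)\rVert^2\lesssim\log m.\]
Changing one data point changes $n\tilde\mu(\Phi)$ by a difference $\Phi(y)-\Phi(y')$ with $y,y'$ on the grid, and there are at most $(m+1)^{2d}$ such differences. Lemma \ref{lem:noise}, after rescaling, yields private estimates $c_\xi$ with
\[\esp\big[\lvert c_\xi-\tilde\mu(e_\xi)\rvert^2\big]\lesssim\frac{\lvert\xi\rvert^d\,\ell\log m}{\bar n^2}.\]
We output a probability measure $\nu$ on the grid that minimizes $\sum_\xi\lvert\xi\rvert^{-2d}\lvert\nu(e_\xi)-c_\xi\rvert^2$.

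Every $f\in\Cku d$ extends to a $2$-periodic function of bounded Sobolev norm $H^d$, so that $\sum_\xi\lvert\xi\rvert^{2d}\lvert\hat f_\xi\rvert^2\lesssim1$. By the Cauchy--Schwarz inequality, the frequencies $\lvert\xi\rvert>m^2$ contribute $O(m^{-d})$ in uniform norm. Using the minimality of $\nu$ for the other frequencies,
\[\lvert\nu(f)-\tilde\mu(f)\rvert\lesssim m^{-d}+\Big(\sum_{0<\lvert\xi\rvert\le m^2}\lvert\xi\rvert^{-2d}\lvert c_\xi-\tilde\mu(e_\xi)\rvert^2\Big)^{1/2}.\]
The observable has disappeared from this bound, whose expectation is $O(\sqrt\ell\,\log m/\bar n)$.

\subsection{Dyadic decomposition}

For the upper bound of Theorem \ref{th:B}, pad the array with zeros so that $n$ is a power of $2$, and let $D=(1+\log_2n)^d$. Consider the vector of the counts of $x$ in all dyadic boxes. Changing one bit changes it by one of $n^d$ vectors of norm $\sqrt D$, up to sign. We release this vector plus $\sqrt D\,W$, with $W$ given by Lemma \ref{lem:noise}.

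Each orthant $\{i\le t\}$ is a disjoint union of at most $D$ dyadic boxes. Summing the corresponding noisy counts estimates $Sx(t)$ with mean squared error $O\big(D^2\eps^{-2}\min(\log n,\log(\eps/\delta))\big)$, for every $t$. The bound on the mean absolute error follows by the Cauchy--Schwarz inequality.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Privacy along a tree}\label{sec:tree}

\subsection{The main estimate}

Consider a rooted tree of depth $T$ in which each internal node has $B\ge2$ children. Let $\mathcal L$ be its set of leaves, and $N=B^T$. We identify a node $I$ with the set of leaves below it and give it the weight $\omega(I)=\lvert I\rvert/N$, so that each generation has total weight $1$. Sums over $I$ run over internal nodes.

We assume that each internal node $I$ comes with a function $\tau_I:\mathcal L\to[0,1]$ vanishing outside $I$, and with two distinguished children $I^+,I^-$ such that
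\begin{equation}\label{eq:gap}
\min_{I^+}\tau_I-\max_{I^-}\tau_I\ge\frac12.
\end{equation}

Let $X$ be a random element of $\mathbb Z^{\mathcal L}$, and let $Y$ be another random variable, to be thought of as the published information. We write $\one_i$ for the indicator of the leaf $i$. Privacy will enter only through the following hypothesis, for some $\beta\ge0$:
\begin{equation}\label{eq:H}
\esp F(X+\one_i,Y)\le e^2\esp F(X,Y)+\beta\qquad\text{for all $i$ and all measurable $0\le F\le1$.}
\end{equation}
Given arbitrary estimators $\hat z_I(Y)$ of the coefficients of $X$, we denote their errors by
\begin{equation}\label{eq:z}
z_I=\sum_{i\in\mathcal L}\tau_I(i)X_i-\hat z_I(Y).
\end{equation}

\begin{prop}\label{prop:main}
There are $c_0,\beta_0,T_0>0$, depending only on $B$, with the following property. Assume \eqref{eq:gap} and \eqref{eq:H} with $\beta\le\beta_0$ and $T\ge T_0$, and put
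\[\ell=\min\Big(T,\log\frac1\beta\Big),\qquad\sigma=c_0\sqrt{\ell T}.\]
Then
\[\esp\Big[\frac1T\sum_I\omega(I)\one_{\{\lvert z_I\rvert\le\sigma\}}\Big]\le\frac1{10}.\]
\end{prop}

For the proof we fix
\[\kappa=\frac1{750B},\qquad\eta=\kappa^2\sqrt{\ell/T}\le\kappa^2,\qquad\sigma=\frac{\eta T}A,\]
where $A=A(B)$ is chosen in Section \ref{sec:concl}; thus $c_0=\kappa^2/A$. We take $\beta_0\le1/e$, so that $\ell\ge1$, and $T_0$ large enough that $\sigma\ge1/\kappa$.

\subsection{A path with two biases}

In this subsection and the next, the values of $X$ and $Y$ are fixed.

Let $\phi=\tanh$. We shall use that $\lvert\phi\rvert\le1$, $0\le\phi'\le1$, $\lvert\phi''\rvert\le1$, and $\phi'\ge2/5$ on $[-1,1]$. The number $a_I=\phi'(z_I/\sigma)$ is a smooth indicator that the coefficient at $I$ is accurate. We accumulate these numbers over subtrees by setting $G_I=0$ for leaves and
\[G_I=a_I+\frac1B\sum_{J\text{ child of }I}G_J=\sum_{J\subseteq I}\frac{\lvert J\rvert}{\lvert I\rvert}\,a_J\]
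for internal nodes. At the root this is $G:=\sum_I\omega(I)a_I$.

With $\chi(t)=\max(-1,\min(1,t))$, define
\[\Delta_I=G_{I^+}-G_{I^-},\qquad\theta_I=\eta\Big(\phi\big(z_I/\sigma\big)+\chi(\kappa\Delta_I)\Big).\]
Note that $\lvert\theta_I\rvert\le2\eta\le1/2$. Starting at the root, move from $I$ to $I^\pm$ with probability $(1\pm\theta_I)/B$, and to each other child with probability $1/B$. Writing $r_I=\one_{I^+}-\one_{I^-}$, the leaf $i$ is reached with probability
\[\pi_i=\pi_i(X,Y)=\frac1N\prod_{I\ni i}\big(1+r_I(i)\theta_I\big).\]
We denote by $\esp_\pi$ the average over a leaf $i$ of law $\pi$.

Thanks to the second term of $\theta_I$, this path meets almost as many accurate coefficients as a uniform path would.

\begin{lemm}\label{lem:steer}
We have $\esp_\pi\big[\sum_{I\ni i}a_I\big]\ge G-\kappa T$.
\end{lemm}

\begin{proof}
Since $\lvert\phi\rvert\le1$,
\[\theta_I\Delta_I\ge\eta\lvert\Delta_I\rvert\big(\min(1,\kappa\lvert\Delta_I\rvert)-1\big)\ge-\frac\eta\kappa\ge-\kappa.\]
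If the path is at $I$ and $J$ denotes its next node, then
\[\esp_\pi[G_J\mid i\in I]=G_I-a_I+\frac{\theta_I\Delta_I}B\ge G_I-a_I-\kappa.\]
We sum these inequalities over the $T$ steps, and use that $G_J=0$ at the leaves.
\end{proof}

\subsection{The effect of one more point}

Let
\[\Lambda_i=\log\frac{\pi_i(X+\one_i,Y)}{\pi_i(X,Y)}.\]
The next lemma says that adding a point at the selected leaf makes this leaf more likely to be selected, by an amount proportional to the number of accurate scales.

\begin{lemm}\label{lem:gain}
We have $\Lambda_i\le4A$ for all $i$, and
\[\esp_\pi[\Lambda_i]\ge\frac A{2B}\Big(\frac GT-15\kappa\Big).\]
\end{lemm}

\begin{proof}
Fix a leaf $i$, and mark with a prime the quantities computed from $(X+\one_i,Y)$. We have $z'_J=z_J+\tau_J(i)$. Hence $a'_J=a_J$ unless $i\in J$, and $\lvert a'_J-a_J\rvert\le1/\sigma$ in all cases. Only one node per generation contains $i$, so for every node $J$,
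\[\lvert G'_J-G_J\rvert\le\frac1\sigma\big(1+B^{-1}+B^{-2}+\cdots\big)\le\frac2\sigma,\]
and $G'_J=G_J$ if $i\notin J$. It follows that $\lvert\Delta'_I-\Delta_I\rvert\le2/\sigma$. Taylor's formula then gives, for $I\ni i$,
\begin{equation}\label{eq:dtheta}
\theta'_I-\theta_I=\frac\eta\sigma\big(a_I\tau_I(i)+E_I(i)\big),\qquad\lvert E_I(i)\rvert\le\frac1{2\sigma}+2\kappa\le3\kappa.
\end{equation}

By the product formula for $\pi_i$,
\[\Lambda_i=\sum_{I\ni i}\log\big(1+u_I(i)\big),\qquad u_I(i)=\frac{r_I(i)(\theta'_I-\theta_I)}{1+r_I(i)\theta_I}.\]
From \eqref{eq:dtheta} we get $\lvert u_I(i)\rvert\le4\eta/\sigma\le1/2$. In particular $\Lambda_i\le4\eta T/\sigma=4A$.

For the lower bound, condition on $i\in I$. The path enters $I^\pm$ with probability $(1\pm\theta_I)/B$, and this cancels the denominator of $u_I$. By \eqref{eq:dtheta} and \eqref{eq:gap},
\begin{align*}
\esp_\pi[u_I(i)\mid i\in I]
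&=\frac1B\Big(\esp_\pi[\theta'_I-\theta_I\mid i\in I^+]-\esp_\pi[\theta'_I-\theta_I\mid i\in I^-]\Big)\\
&\ge\frac\eta{B\sigma}\Big(\frac{a_I}2-6\kappa\Big).
\end{align*}
Moreover $\log(1+u)\ge u-u^2$ for $\lvert u\rvert\le1/2$, and
\[u_I(i)^2\le\frac{16\eta^2}{\sigma^2}\le\frac{16\kappa^3\eta}\sigma\le\frac{\kappa\eta}{B\sigma}.\]
Summing over the nodes, we obtain
\[\esp_\pi[\Lambda_i]\ge\frac\eta{2B\sigma}\esp_\pi\Big[\sum_{I\ni i}(a_I-14\kappa)\Big].\]
We conclude with Lemma \ref{lem:steer} and the relation $\eta/\sigma=A/T$.
\end{proof}

\begin{rema}
The bound $\lvert G'_J-G_J\rvert\le2/\sigma$ is the crux of the argument. Although $G_J$ can be as large as $T$, it is hardly more sensitive to one point than a single $a_J$ is. This is why the second bias only causes the small error $2\kappa$ in \eqref{eq:dtheta}.
\end{rema}

\subsection{Conclusion of the proof}\label{sec:concl}

We now let $(X,Y)$ be random and draw $i$ according to $\pi(X,Y)$. Suppose that the conclusion of Proposition \ref{prop:main} fails. Since $a_I\ge2/5$ when $\lvert z_I\rvert\le\sigma$, we have $\esp[G]\ge T/25$. As $15\kappa\le1/50$, Lemma \ref{lem:gain} gives $\esp[\Lambda_i]\ge A/(100B)$. Together with $\Lambda_i\le4A$, this implies
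\[\pr\Big[\Lambda_i\ge\frac A{200B}\Big]\ge2p,\qquad\text{where } p:=\frac1{1600B}.\]

To deal with $\beta$, we need $\pi$ to be spread out. The squares of the transition probabilities from $I$ sum to $(B+2\theta_I^2)/B^2\le(1+4\eta^2)/B$. By induction on the depth,
\[\esp_\pi[N\pi_i]=N\sum_{j\in\mathcal L}\pi_j^2\le e^{4\eta^2T}\le e^{\ell/2}.\]
By Markov's inequality, the event
\[\mathcal E=\Big\{\Lambda_i\ge\frac A{200B}\ \text{ and }\ N\pi_i\le\frac{e^{\ell/2}}p\Big\}\]
thus has probability at least $p$. On $\mathcal E$ we have $\pi_i(X+\one_i,Y)\le H/N$, where $H=e^{4A+\ell/2}/p$.

For each leaf $j$, apply \eqref{eq:H} to $F=\min(1,N\pi_j/H)$ and multiply by $H/N$. Summing over $j$ and using $\sum_j\pi_j=1$, we get
\[p\,e^{A/(200B)}\le\esp\big[e^{\Lambda_i}\one_{\mathcal E}\big]\le\sum_{j\in\mathcal L}\esp\Big[\min\Big(\pi_j(X+\one_j,Y),\frac HN\Big)\Big]\le e^2+\beta H.\]
Choose $A$ such that the left-hand side exceeds $e^2+1$. Then choose $\beta_0$ such that $\sqrt{\beta_0}\,e^{4A}/p\le1$. Since $\beta e^{\ell/2}\le\sqrt\beta$, we have $\beta H\le1$, a contradiction. Proposition \ref{prop:main} is proved. \qed

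\subsection{Random data sets}

It remains to produce pairs $(X,Y)$ satisfying \eqref{eq:H}. From now on,
\[k=\lfloor1/\eps\rfloor\ge\frac1{2\eps},\]
and $X=(X_i)$ is a finite family of independent integers with $\pr[X_i=j]$ proportional to $e^{-\lvert j\rvert}$. Given an integer $K\ge1$, let $\bar X_i$ be the point of $[-K,K]$ closest to $X_i$. Then
\begin{equation}\label{eq:clip}
\pr[X_i\ne\bar X_i]\le e^{-K},\qquad\esp[X_i-\bar X_i]=0,\qquad\esp\big[(X_i-\bar X_i)^2\big]\lesssim e^{-K}.
\end{equation}

\begin{lemm}\label{lem:prior}
Suppose that a data set is associated with each value of $\bar X$, in such a way that changing one coordinate of $\bar X$ by $1$ changes at most $k$ entries. Let $Y$ be the output of an $(\eps,\delta)$-private mechanism on this data set. Then \eqref{eq:H} holds with $\beta=2\delta/\eps$.
\end{lemm}

\begin{proof}
Let $P_y$ be the law of $Y$ given $X=y$. Using the definition of privacy $k$ times, for $0\le F\le1$,
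\[P_y(F)\le e^{k\eps}P_{y+\one_i}(F)+\delta\,\frac{e^{k\eps}-1}{e^\eps-1}\le e\,P_{y+\one_i}(F)+\frac{2\delta}\eps.\]
Apply this to $F(y+\one_i,\cdot)$, multiply by $\pr[X=y]$ and sum over $y$. We conclude with $\pr[X=y]\le e\pr[X=y+\one_i]$.
\end{proof}

In the next two sections, $\delta_0\le\min(1/4,\beta_0/2)$, so that $\beta\le\beta_0$ and $\log(1/\beta)\asymp\log(\eps/\delta)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lower bound against regular test functions}\label{sec:A}

\subsection{Assembling a test function}

We use the tree of $5$-adic subcubes of $[0,1]^d$ down to generation $T$. Thus $B=5^d$, and $\omega(I)$ is the volume of $I$. Fix a smooth function $\psi$ with values in $[0,1]$, supported in $[1/5,4/5]^d$ and equal to $1$ on $[2/5,3/5]^d$. Let $\psi_I$ be its copy on the cube $I$, obtained by translating and rescaling the variable.

The following lemma is a converse to the decomposition method: if most coefficients of a measure are large, then so is its dual norm. The stopping argument goes back to \cite{AKT}.

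\begin{lemm}\label{lem:test}
Let $\nu$ be a finite signed measure on $[0,1]^d$ and let $\rho>0$. If
\[\frac1T\sum_I\omega(I)\one_{\{\lvert\nu(\psi_I)\rvert\le\rho\}}\le\frac15,\]
then $\lVert\nu\rVert_{\Cku d}\gtrsim\rho\sqrt T$.
\end{lemm}

\begin{proof}
Put $f_I=\pm\omega(I)\psi_I$, the sign being that of $\nu(\psi_I)$. For $0\le j<T$, let $u_j$ be the tensor of derivatives of order $d$ of $\sum f_I$, the sum being over generation $j$. The function $u_j$ is bounded by $C$, is $C5^j$-Lipschitz, and has mean zero on each cube of generation $j$. Therefore
\[\Big\lvert\int u_j\cdot u_{j'}\Big\rvert\lesssim5^{-\lvert j-j'\rvert},\]
and $g_j=u_0+\dots+u_{j-1}$ satisfies $\int\lvert g_T\rvert^2\lesssim T$.

Let $v_j$ be the function equal, on each cube of generation $j$, to the average of $g_T$ on that cube. Then $(v_j)$ is a martingale for the Lebesgue measure. The average defining $v_j$ is also the average of $g_j$, and $g_j$ is $C5^j$-Lipschitz. Hence $\lvert g_j-v_j\rvert\le C$. By Doob's inequality there is $\lambda=\lambda(d)$ such that the set where $\max_j\lvert v_j\rvert>\lambda\sqrt T$ has volume at most $1/5$.

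We retain a cube $I$ of generation $j<T$ if $\lvert v_0\rvert,\dots,\lvert v_j\rvert$ are all at most $\lambda\sqrt T$ on $I$. Let $f$ be the sum of the $f_I$ over the retained cubes. Given a point interior to a leaf, the retained cubes containing it are those of generations $0,\dots,j$ for some $j$. At this point,
\[\lvert D^df\rvert=\lvert g_j+u_j\rvert\le\lambda\sqrt T+C.\]
As $f$ is smooth, this bound holds everywhere. The derivatives of lower order are bounded by convergent geometric series, so $f/(C\sqrt T)\in\Cku d$.

In each generation, the discarded cubes have total volume at most $1/5$. Hence
\[\nu(f)=\sum_{I\text{ retained}}\omega(I)\lvert\nu(\psi_I)\rvert\ge\Big(1-\frac15-\frac15\Big)\rho T,\]
and the lemma follows.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:A}}

Let $T$ be the largest integer such that $N=5^{dT}$ and $K=\lceil2\log N\rceil$ satisfy $2KN\le\bar n$. Then $T\asymp\log\bar n$, and $T\ge T_0$ if $n_0$ is large enough.

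Denote by $y_i$ the center of the leaf $i$, and set $\tau_I(i)=\psi_I(y_i)$. Condition \eqref{eq:gap} holds with $I^+$ the central child of $I$ and $I^-$ a corner child.

Since $2KkN\le n$, we can reserve $2Kk$ entries of the data set for each leaf. Among the entries reserved for $i$, we place the first $k(K+\bar X_i)$ at $y_i$. All other entries are placed at the origin, where every $\psi_I$ vanishes. Let $x$ be this random data set, and $Y=M(x)$ the measure released by an $(\eps,\delta)$-private mechanism. By Lemma \ref{lem:prior}, we can apply Proposition \ref{prop:main} to the estimators
\[\hat z_I(Y)=\frac nk\,Y(\psi_I)-K\sum_i\tau_I(i).\]

By Markov's inequality, $\frac1T\sum_I\omega(I)\one_{\{\lvert z_I\rvert\le\sigma\}}\le\frac15$ with probability at least $1/2$. By \eqref{eq:clip}, $X=\bar X$ with probability at least $1-1/N$, and in that case
\[z_I=\frac nk\,(\hat\mu_x-Y)(\psi_I).\]
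Both events hold with probability at least $1/4$. Lemma \ref{lem:test} with $\rho=k\sigma/n$ then gives
\[\esp\big[\lVert Y-\hat\mu_x\rVert_{\Cku d}\big]\gtrsim\frac{k\sigma\sqrt T}n\gtrsim\frac{T\sqrt\ell}{\bar n}.\]
The supremum over data sets is at least this average, and $\ell\asymp\min(\log\bar n,\log(\eps/\delta))$. Theorem \ref{th:A} follows. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lower bound for counting}\label{sec:B}

\subsection{Reduction to a coarser grid}

Let $M$ be an $(\eps,\delta)$-private mechanism whose mean squared error is at most $Q$ on every array. Put $K=\lceil d\log n\rceil$ and $w=2Kk$, and let $m=8^T$ be the largest power of $8$ with $2wm\le n$. Since $\eps\ge n^{-1/2}$, we have $T\asymp\log n$, and $T\ge T_0$ for $n$ large enough.

Cut $[2wm]^d$ into blocks of side $2w$, indexed by $[m]^d$. In each block, the \emph{lower corner} is the subcube of side $w$ where all coordinates are in the first half of their range. The \emph{upper corner} is defined likewise with the second halves. In the lower corner of block $i$, set the first $k(K+\bar X_i)$ bits to $1$, in some fixed order. All other bits of the array $x$ are $0$. Lemma \ref{lem:prior} applies to $Y=M(x)$.

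If $q$ lies in the upper corner of block $t$, then $Sx(q)=k\sum_{i\le t}(K+\bar X_i)$. Let $\hat S(t)$ be the average of $Y_q/k$ over that corner, minus $Kt_1\cdots t_d$, and put
\[Z(t)=\sum_{i\le t}X_i-\hat S(t)\qquad(t\in[m]^d).\]
The upper corners cover a proportion at least $16^{-d}$ of $[n]^d$. By \eqref{eq:clip}, replacing $\bar X$ by $X$ adds to each sum a term whose second moment is $O(m^de^{-K})=O(1)$. With norms taken for the uniform probability on $[m]^d$, we get
\begin{equation}\label{eq:red}
\esp\big[\lVert Z\rVert_2^2\big]\lesssim\frac Q{k^2}+1.
\end{equation}
In the same way, if $M$ has mean absolute error at most $Q'$, then $\esp[\lVert Z\rVert_1]\lesssim Q'/k+1$.

\subsection{Haar coefficients of the error}

We use the tree of $8$-adic intervals of $[m]$. For an internal node $I$, let $h_I$ be equal to $-1$ on the left half of $I$, to $1$ on the right half, and to $0$ elsewhere. Set
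\[\tau_I(i)=\frac2{\lvert I\rvert}\sum_{t\ge i}h_I(t).\]
This tent function vanishes outside $I$. At the $j$-th element of $I$, it equals
\[\frac2{\lvert I\rvert}\min\big(j-1,\ \lvert I\rvert-j+1\big)\in[0,1].\]
It is at most $1/4$ on the first child $I^-$ and at least $3/4$ on the fifth child $I^+$, so \eqref{eq:gap} holds.

For a box $R$ that is a product of internal nodes, define $h_R$, $\tau_R$, $r_R$ and $\omega(R)$ as products over the factors. Put
\[z_R=\frac{2^d}{\lvert R\rvert}\sum_th_R(t)Z(t)=\sum_i\tau_R(i)X_i-(\text{a function of }Y).\]
The $h_R$ are orthogonal, so Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\sum_R\omega(R)z_R^2\le4^d\lVert Z\rVert_2^2.
\end{equation}

\subsection{Restriction to lines}

We shall apply Proposition \ref{prop:main} on lines parallel to the first axis. The other directions are handled by orthogonal functions, as in \cite{Roth}. Write $R=I\times R'$, and for $y\in[m]^{d-1}$ define
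\[s(y)=\sum_{R'}r_{R'}(y)\tau_{R'}(y),\qquad\zeta_I(y)=\sum_{R'}r_{R'}(y)\,z_{I\times R'}.\]
(When $d=1$ there is a single line, with $s=1$ and $\zeta_I=z_I$.)

We have $s(y)=\prod_js_1(y_j)$, where $s_1=\sum_Ir_I\tau_I$. The function $s_1$ is at most $T$, and its mean on $[m]$ is at least $T/16$ by \eqref{eq:gap}. So $s_1\ge T/32$ on a proportion at least $1/32$ of $[m]$. Consequently, $s(y)\ge(T/32)^{d-1}$ for a proportion at least $32^{1-d}$ of the points $y$.

Fix such a point $y$. Let $X'=(X_{(i,y)})_{i\in[m]}$, and let $Y'$ consist of $Y$ together with all the other coordinates of $X$. The pair $(X',Y')$ satisfies \eqref{eq:H}, and
\[\frac{\zeta_I(y)}{s(y)}=\sum_{i\in[m]}\tau_I(i)X'_i-(\text{a function of }Y')\]
has the form \eqref{eq:z}. Proposition \ref{prop:main} therefore yields
\begin{equation}\label{eq:line}
\esp\Big[\sum_I\omega(I)\zeta_I(y)^2\Big]\ge\frac9{10}\,T\sigma^2s(y)^2\gtrsim\ell\,T^{2d}.
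\end{equation}

\subsection{End of the proof of Theorem \ref{th:B}}

Each $r_I$ has mean zero and is constant on the children of $I$. The functions $r_{R'}$ are thus orthogonal on $[m]^{d-1}$, with $\lVert r_{R'}\rVert_2^2\le\omega(R')$. Hence the average of $\zeta_I(y)^2$ over all $y$ is at most $\sum_{R'}\omega(R')z_{I\times R'}^2$. Averaging \eqref{eq:line} and using \eqref{eq:bessel}, we obtain
\[\esp\big[\lVert Z\rVert_2^2\big]\gtrsim\ell\,T^{2d}.\]
For $n$ large enough, \eqref{eq:red} gives $Q\gtrsim k^2\ell\,T^{2d}$, which is the claimed lower bound.

Finally, let $d=1$ and consider the mean absolute error. We use Burkholder's weak type inequality \cite{Bur}: the square function of a martingale with terminal value $Z$ exceeds $\lambda$ with probability at most $3\lVert Z\rVert_1/\lambda$. We apply it to the dyadic martingale of $Z$ on $[m]$, whose increment on an $8$-adic interval $I$ is $z_Ih_I/2$.

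By Proposition \ref{prop:main} and Markov's inequality, with probability at least $1/2$ we have $\frac1T\sum_I\omega(I)\one_{\{\lvert z_I\rvert\le\sigma\}}\le\frac15$. In that case, at least half of the points $t\in[m]$ lie in at least $3T/5$ intervals $I$ with $\lvert z_I\rvert>\sigma$. At these points the square function exceeds $\frac\sigma2\sqrt{3T/5}$. Therefore
\[\esp\big[\lVert Z\rVert_1\big]\gtrsim\sigma\sqrt T\gtrsim T\sqrt\ell,\]
and $Q'\gtrsim kT\sqrt\ell$ for $n$ large enough. This completes the proof of Theorem \ref{th:B}. \qed

\begin{thebibliography}{MMRS25}

\bibitem[AKT84]{AKT} M. Ajtai, J. Koml\'os and G. Tusn\'ady, \emph{On optimal matchings}, Combinatorica 4 (1984), 259--264.

\bibitem[APST25]{APST} J. D. Andersson, R. Pagh, T. A. Steiner and S. Torkamani, \emph{Count on your elders: Laplace vs Gaussian noise}, FORC 2025.

\bibitem[BL26]{BL} K. Bairaktari and K. G. Larsen, preprint on the optimality of the binary tree mechanism for private continual counting, 2026 (cited from memory; not used in the proofs).

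\bibitem[BSV24]{BSV} M. Boedihardjo, T. Strohmer and R. Vershynin, \emph{Private measures, random walks, and synthetic data}, Probab. Theory Related Fields 189 (2024).

\bibitem[BUV14]{BUV} M. Bun, J. Ullman and S. Vadhan, \emph{Fingerprinting codes and the price of approximate differential privacy}, STOC 2014.

\bibitem[Bur73]{Bur} D. L. Burkholder, \emph{Distribution function inequalities for martingales}, Ann. Probab. 1 (1973), 19--42.

\bibitem[CSS11]{CSS} T.-H. H. Chan, E. Shi and D. Song, \emph{Private and continual release of statistics}, ACM Trans. Inf. Syst. Secur. 14 (2011).

\bibitem[DMNS06]{DMNS} C. Dwork, F. McSherry, K. Nissim and A. Smith, \emph{Calibrating noise to sensitivity in private data analysis}, TCC 2006.

\bibitem[DNPR10]{DNPR} C. Dwork, M. Naor, T. Pitassi and G. N. Rothblum, \emph{Differential privacy under continual observation}, STOC 2010.

\bibitem[ENU20]{ENU} A. Edmonds, A. Nikolov and J. Ullman, \emph{The power of factorization mechanisms in local and central differential privacy}, STOC 2020.

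\bibitem[FMST24]{FMST} V. Feldman, A. McMillan, S. Sivakumar and K. Talwar, \emph{Instance-optimal private density estimation in the Wasserstein distance}, arXiv:2406.19566.

\bibitem[Hal81]{Hal} G. Hal\'asz, \emph{On Roth's method in the theory of irregularities of point distributions}, in Recent progress in analytic number theory, vol.~2, Academic Press, 1981.

\bibitem[HUU23]{HUU} M. Henzinger, J. Upadhyay and S. Upadhyay, \emph{Almost tight error bounds on differentially private continual counting}, SODA 2023.

\bibitem[HVZ23]{HVZ} Y. He, R. Vershynin and Y. Zhu, \emph{Algorithmically effective differentially private synthetic data}, COLT 2023.

\bibitem[Klo18]{Klo} B. R. Kloeckner, \emph{Empirical measures: regularity is a counter-curse to dimensionality}, arXiv:1802.04038.

\bibitem[MMRS25]{MMRS} C. Musco, C. Musco, L. Rosenblatt and A. V. Singh, \emph{Sharper bounds for Chebyshev moment matching, with applications}, COLT 2025.

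\bibitem[MNT20]{MNT} J. Matou\v sek, A. Nikolov and K. Talwar, \emph{Factorization norms and hereditary discrepancy}, Int. Math. Res. Not. (2020).

\bibitem[NTZ13]{NTZ} A. Nikolov, K. Talwar and L. Zhang, \emph{The geometry of differential privacy: the sparse and approximate cases}, STOC 2013.

\bibitem[Rot54]{Roth} K. F. Roth, \emph{On irregularities of distribution}, Mathematika 1 (1954), 73--79.

\bibitem[SU16]{SU} T. Steinke and J. Ullman, \emph{Between pure and approximate differential privacy}, J. Privacy and Confidentiality 7 (2016).

\bibitem[XWG11]{XWG} X. Xiao, G. Wang and J. Gehrke, \emph{Differential privacy via wavelet transforms}, IEEE Trans. Knowl. Data Eng. 23 (2011).

\end{thebibliography}

\end{document}
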